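\documentclass[a4paper,twoside,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}

\title[Irrational compactifications of $\C^n$]{Projective compactifications of $\C^n$ that are not rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\geq 1008$, the complex manifold $\C^n$ is the complement of a divisor in a smooth projective variety which is not rational, and not even rationally connected. Hence Kodaira's theorem on the rationality of the compactifications of $\C^2$ does not extend to all dimensions, even among projective manifolds. Our examples are birational to the product of a projective space with a finite quotient of a power of a K3 surface.
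\newline
Nous montrons que, pour $n\geq 1008$, la vari\'et\'e complexe $\C^n$ est le compl\'ementaire d'un diviseur dans une vari\'et\'e projective lisse qui n'est pas rationnelle, ni m\^eme rationnellement connexe. Le th\'eor\`eme de Kodaira sur la rationalit\'e des compactifications de $\C^2$ ne s'\'etend donc pas \`a toutes les dimensions, m\^eme dans le cadre projectif. Nos exemples sont birationnels au produit d'un espace projectif par un quotient fini d'une puissance d'une surface K3.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$ and $D\subset X$ a proper closed analytic subset. We say that $X$ is a {\bf compactification} of $\C^n$, with boundary $D$, if there is a biholomorphism
\begin{equation}\label{eq:compactification}
X\setminus D\stackrel{\sim}{\longrightarrow}\C^n.
\end{equation}
No condition is imposed on the growth of this map along $D$. If it is meromorphic on $X$, then $X$ is bimeromorphic to $\bbP^n$. Kodaira \cite{Kodaira} proved that for $n=2$ no such hypothesis is needed: every compactification of $\C^2$ is a rational surface. The rationality problem asks whether the same is true in higher dimension.

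When $X$ is projective, $X\setminus D$ is an algebraic variety. The problem is then to decide whether an algebraic variety biholomorphic to $\C^n$ must be birational to $\C^n$. We show that the answer is negative.

\begin{theorem}\label{t:main}
There is a smooth projective variety $Q$, of dimension $224$ and of Kodaira dimension zero, with the following property. For every $n\geq 1008$ there exist a smooth projective variety $X$ birational to $Q\times\bbP^{n-224}$, and a normal crossing divisor $D\subset X$, such that $X\setminus D$ is affine and biholomorphic to $\C^n$.

In particular, $X$ is a projective compactification of $\C^n$ which is not rationally connected. It is therefore not rational, stably rational or unirational.
\end{theorem}

A factor $\bbP^{n-224}$ of positive dimension cannot be avoided, because all the plurigenera of a compactification of $\C^n$ vanish \cite{Kodaira}. The bound $1008$ is the one given by our construction, and we have not tried to optimize it.

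Besides classical results, the proof uses one recent theorem, which is for now available in preprint form. This is the criterion of An, Du, Guo, Wang and Xie for the Oka property, stated as Theorem \ref{t:criterion}. It is applied once, in Proposition \ref{p:retract}.

\vskip 0.5cm

{\bf Motivation.}
The study of compactifications of $\C^n$ goes back to Hirzebruch's list of problems \cite{Hirzebruch}; see \cite{PS} for a survey. In dimension two, Kodaira's theorem was completed by Morrow's description of the boundaries \cite{Morrow}. In higher dimension, rationality has been obtained under additional assumptions. The projective compactifications of $\C^3$ with second Betti number one are classified, and they are rational (see \cite{Furushima} and the references there). Li and Zhou \cite{LZ} proved that a K\"ahler compactification of $\C^n$ whose boundary is a smooth hypersurface is $\bbP^n$.

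It is known that a biholomorphism between algebraic varieties can change the birational type. In Serre's example \cite[Chapter VI]{Hartshorne}, an affine line bundle over an elliptic curve is biholomorphic to $(\C^*)^2$. There, the irrationality comes from a holomorphic one-form, and it is visible in the cohomology. This cannot happen for $\C^n$: by Hodge theory, a projective compactification of a contractible variety has no nonzero holomorphic form of positive degree.

The problem is related to two questions on exotic affine spaces, discussed in \cite{Zaidenberg}. One asks whether smooth contractible varieties are rational; for surfaces this is a question of Van de Ven, answered positively by Gurjar and Shastri \cite{GS}. The other asks whether an affine variety biholomorphic to $\C^n$ is isomorphic to $\C^n$. A negative answer to either of them does not suffice for Theorem \ref{t:main}. We need a single variety which is irrational, contractible, and as rich in entire maps as $\C^n$. The difficulty is that removing divisors, which is the usual way to kill homology, tends to make a variety hyperbolic.

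\vskip 0.5cm

{\bf Idea of the proof.}
We kill homology by monodromy. The starting point is the affine surface $y^2=x^3+z^7+1$. It is birational to a K3 surface $S$ with an automorphism $\sigma$ of order $42$ (see Kond\=o \cite{Kondo}). In Section \ref{s:threefold} we construct from it a threefold $V$ with two properties: all the eigenvalues of $\sigma$ on its reduced homology have order $42$, and a Zariski open subset of $V$ is the image of an entire map. The equation of $V$ is modelled on those of the contractible surfaces of tom Dieck and Petrie \cite{tDP}.

In Section \ref{s:group} we choose a subgroup $G\subset\langle\sigma\rangle^{r}$, with $r=112$. It is large enough that no trivial character occurs in the reduced homology of $V^r$, in any characteristic. It is small enough that $S^r/G$ satisfies the Reid--Tai condition, so that a resolution $Q$ of this quotient has Kodaira dimension zero (compare \cite{KL}). We are able to meet both requirements because $42$ has three prime factors.

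In Section \ref{s:contractible} we form a bundle over $(\C^*)^r$ with fiber $V^r$ and monodromy $G$, and we extend it over $\C^r$ with affine spaces as special fibers. This is an affine modification in the sense of \cite{KZ}. The total space $Y$ is contractible. The underlying mechanism, that a monodromy whose order is not a prime power contributes nothing to integral homology, is the one behind Brieskorn's homology spheres \cite{Brieskorn}.

In Section \ref{s:proof} we deduce that $Y$ is a holomorphic retract of $\C^{5r}$, and then that $Y\times\C^{5r}$ is biholomorphic to $\C^{9r}$. This last step is a general fact about retracts, which we derive in the Appendix from the Anders\'en--Lempert theorem. Section \ref{s:more} counts the birational types that we obtain.

\section{A threefold with an automorphism of order $42$}\label{s:threefold}

Consider the hypersurface $\VV\subset\C^5$, with coordinates $(\tau,u,v,w,z)$, defined by
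\begin{equation}\label{eq:family}
\frac{(1+\tau wv)^2-(1+\tau wu)^3}{\tau w}=w^5(1+\tau z^7).
\end{equation}
The left hand side is the polynomial $2v-3u+\tau w(v^2-3u^2)-\tau^2w^2u^3$. We denote by $V_\tau\subset\C^4$ the fiber of $\VV$ over $\tau$, and we set $V:=V_1$. Every fiber contains the origin, and
$$V_0=\{2v-3u=w^5\}\simeq\C^3.$$
The group $\C^*$ acts on $\VV$ by
\begin{equation}\label{eq:action}
s\cdot(\tau,u,v,w,z)=(s^{42}\tau,\ s^{-35}u,\ s^{-35}v,\ s^{-7}w,\ s^{-6}z).
\end{equation}
Thus $V_\tau\simeq V$ for $\tau\neq0$. The element $\zeta=e^{2\pi i/42}$ induces an automorphism $\sigma$ of $V$, of order $42$.

The divisor $P=V\cap\{w=0\}$ is the plane $\{w=0,\ 2v=3u\}$. Along $P$, the derivative of the equation with respect to $v$ equals $2$, so that $V$ is smooth there, with local coordinates $(w,u,z)$. Outside $P$, the functions
$$x=\frac{1+wu}{w^2},\qquad y=\frac{1+wv}{w^3}$$
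turn the equation into $w^5(y^2-x^3-z^7-1)=0$. We get an isomorphism
\begin{equation}\label{eq:product}
V\setminus P\simeq M\times\C^*_w,\qquad\text{where}\quad M:=\{y^2=x^3+z^7+1\}\subset\C^3,
\end{equation}
under which
\begin{equation}\label{eq:sigma}
\sigma(x,y,z,w)=(\zeta^{14}x,\ -y,\ \zeta^{-6}z,\ \zeta^{-7}w).
\end{equation}
We also write $\sigma$ for the induced automorphism of $M$. Since $M$ is smooth, the projection $\tau:\VV\to\C$ is a smooth morphism.

\subsection{Homology}

Let $\Phi_{42}$ denote the $42$nd cyclotomic polynomial.

\begin{lemma}\label{l:homology}
The threefold $V$ is connected and simply connected. Its reduced integral homology is a free abelian group, annihilated by $\Phi_{42}(\sigma_*)$.
\end{lemma}

\begin{proof}
By a theorem of Pham \cite{Pham}, $M$ retracts by deformation onto the join $\mu_3*\mu_2*\mu_7$ of three groups of roots of unity, equivariantly for the action of $\mu_3\times\mu_2\times\mu_7$ on $(x,y,z)$. So $M$ is simply connected, and its reduced homology is concentrated in degree two, where it is the tensor product of the augmentation ideals of $\Z[\mu_3]$, $\Z[\mu_2]$ and $\Z[\mu_7]$. By \eqref{eq:sigma}, the eigenvalues of $\sigma_*$ on this free abelian group are the twelve primitive $42$nd roots of unity.

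The fundamental group of $V\setminus P$ is infinite cyclic. It is generated by a meridian of $P$, since $w$ vanishes to order one along $P$. Hence $V$ is simply connected. By the Thom isomorphism, $H_i(V,V\setminus P)\simeq H_{i-2}(P)$ vanishes for $i\neq2$, and the boundary map $H_2(V,V\setminus P)\to H_1(V\setminus P)$ is bijective. It follows that $H_i(V\setminus P)\to H_i(V)$ is bijective for $i\geq2$. As $\sigma$ acts trivially on the homology of $\C^*_w$, we obtain equivariant isomorphisms
$$H_2(V)\simeq H_3(V)\simeq H_2(M),$$
and the other reduced homology groups vanish.
\end{proof}

\subsection{Entire maps}

A complex manifold $W$ is {\bf strongly dominable} if, for every $p\in W$, there is a holomorphic map $\C^{\dim W}\to W$ sending $0$ to $p$, with invertible differential at $0$.

\begin{lemma}\label{l:dominable}
The Zariski open subset $V^\circ:=V\setminus\{1+wu=1+wv=0\}$ is strongly dominable.
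\end{lemma}

\begin{proof}
We uniformize the cubics $y^2=x^3+c$ simultaneously, as is done for elliptic surfaces in \cite{BL}. The Weierstrass sigma function with invariants $(g_2,g_3)=(0,-4)$ has a hexagonal lattice. It can therefore be written $\xi F(\xi^6)$, where $F$ is entire, has simple zeros, and satisfies $F(0)=1$. For $(\xi,z)\in\C^2$, put $c=1+z^7$ and
$$f=\xi F(c\xi^6),\qquad a=f'^2-ff'',\qquad b=af'-\tfrac12a'f,$$
where primes on $f$ and $a$ denote derivatives with respect to $\xi$.

For $c\neq0$, the function $f$ is, by homogeneity, the sigma function with invariants $(0,-4c)$. We then have $a/f^2=\wp$ and $b/f^3=-\wp'/2$. For $c=0$ we have $f=\xi$ and $a=b=1$. In both cases
\begin{equation}\label{eq:weierstrass}
b^2=a^3+cf^6,
\end{equation}
and $\xi\mapsto(a/f^2,b/f^3)$ is a local biholomorphism from $\{f\neq0\}$ onto the smooth part of the affine cubic $y^2=x^3+c$.

By interpolation on a discrete subset of $\C$, there is an entire function $\varphi$ such that $\varphi(0)=0$, and $6\varrho F'(\varrho)e^{\varphi(\varrho)}=1$ at every zero $\varrho$ of $F$. Introduce a third variable $\eta$, and set
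$$\lambda=\exp\big(\varphi(c\xi^6)+\eta f\big).$$
On the hypersurface $\{f=0\}\subset\C^3$ we have $\lambda f'=1$, and therefore $\lambda^2a=\lambda^3b=1$. Since $f'$ does not vanish on this hypersurface, the functions
$$w=\lambda f,\qquad u=\frac{\lambda^2a-1}{\lambda f},\qquad v=\frac{\lambda^3b-1}{\lambda f}$$
are entire. By \eqref{eq:weierstrass}, the map $\Theta(\xi,z,\eta)=(u,v,w,z)$ takes its values in $V$. It takes them in $V^\circ$, because $a$ and $b$ have no common zero. It remains to check that every $p\in V^\circ$ has a preimage at which $\diff\Theta$ is invertible.

Assume first that $p\notin P$. In the coordinates \eqref{eq:product},
$$\Theta(\xi,z,\eta)=(a/f^2,\ b/f^3,\ z,\ \lambda f).$$
The point $(x(p),y(p))$ is not the origin, so it is a smooth point of its cubic. We choose $\xi$ above it, with $f\neq0$, and then $\eta$ such that $\lambda f=w(p)$. The first three components do not depend on $\eta$ and have rank two, while $\partial(\lambda f)/\partial\eta=\lambda f^2\neq0$. So $\diff\Theta$ is invertible at this point.

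For $p\in P$, we use the expansions $w=\xi+O(\xi^2)$ and $u=2\eta+O(\xi)$. They show that $\Theta$ maps the plane $\{\xi=0\}$ onto $P$, with invertible differential along this plane.
\end{proof}

\section{A finite quotient of a power of a K3 surface}\label{s:group}

Let $A$ be a set with $37$ elements, and let $B$ be the set of the $75$ symbols $0$, $j'$, $j''$, where $1\leq j\leq37$. Put
$$R=A\sqcup B,\qquad r=|R|=112.$$
Let $(e_i)$ be the standard basis of $\F_3^B$, and let $H\subset\F_3^B$ be the subspace spanned by
\begin{equation}\label{eq:generators}
e_0+e_{j'}+e_{j''}\quad(1\leq j\leq37)\qquad\text{and}\qquad e_{1'}+e_{2'}+\cdots+e_{37'}.
\end{equation}
We define three vector spaces:
\begin{align*}
G_2&=\Big\{a\in\F_2^R\ \Big|\ a\text{ is constant on }A,\ \ \sum_{i\in B}a_i=0\Big\},\\
G_3&=\Big\{a\in\F_3^R\ \Big|\ \sum_{i\in A}a_i=0,\ \ a_{|B}\in H\Big\},\\
G_7&=\Big\{a\in\F_7^R\ \Big|\ \sum_{i\in R}a_i=0\Big\}.
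\end{align*}
By the Chinese remainder theorem, $G:=G_2\times G_3\times G_7$ is a subgroup of $(\Z/42\Z)^R$. We denote by $\Lambda\subset\Z^R$ its preimage. The group $G$ acts faithfully on $V^r$ and on $M^r$, the element $a$ acting by $(\sigma^{a_i})_{i\in R}$.

For $p\in\{2,3,7\}$, call a subset of $R$ {\bf $p$-balanced} if it is the support of a vector of $\F_p^R$ orthogonal to $G_p$.

\begin{lemma}\label{l:group}
The group $G$ has the following properties.
\begin{itemize}
\item[(i)] A nonempty subset of $R$ is $p$-balanced for at most one $p\in\{2,3,7\}$.
\item[(ii)] If $a\in\Lambda$ is nonzero and has nonnegative entries, then $\sum_{i\in R}a_i\geq42$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We first note that no vector $c\in\F_3^B$ of support $B$ is orthogonal to $H$. Indeed, three nonzero elements of $\F_3$ with sum zero are equal. So the first generators in \eqref{eq:generators} force $c$ to be constant, and its product with the last generator is $37c_0\neq0$.

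Now let $I\subset R$ be nonempty. From the definitions we get:
\begin{itemize}
\item if $I$ is $2$-balanced, then $|I\cap A|$ is even, and $I\cap B$ is $\emptyset$ or $B$;
\item if $I$ is $3$-balanced, then $I\cap A$ is $\emptyset$ or $A$, and $I\cap B\neq B$;
\item if $I$ is $7$-balanced, then $I=R$.
\end{itemize}
Since $|A|$ is odd, any two of these conclusions are incompatible.

(ii) Suppose that the sum is less than $42$. Being divisible by $7$, it is at most $35$, so at most $35$ entries of $a$ are nonzero. In particular one of the entries indexed by $A$ vanishes. They are then all even, and $\sum_Aa_i$ is divisible by $6$.

For the same reason, there is an index $j$ with $a_{j'}=a_{j''}=0$. When the reduction of $a_{|B}$ modulo $3$ is written as a combination of the vectors \eqref{eq:generators}, the coefficient of the last one is $a_{j'}-a_{j''}=0$. Hence $\sum_Ba_i$ is divisible by $3$. It is also even. The total sum is thus a positive multiple of $42$, a contradiction.
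\end{proof}

The first property controls the action of $G$ on homology.

\begin{proposition}\label{p:characters}
Let $k$ be an algebraically closed field of characteristic $\ell>0$, and let $q>0$. Then every composition factor of the $G$-module $H_q(V^r,k)$ is a nontrivial character.
\end{proposition}

\begin{proof}
The roots of $\Phi_{42}$ in $k$ have order exactly $42/\gcd(42,\ell)$. By Lemma \ref{l:homology} and the K\"unneth formula, each composition factor of $H_q(V^r,k)$ is a character
$$\chi(a)=\prod_{i\in I}\lambda_i^{a_i},$$
where $I\subset R$ is nonempty and the $\lambda_i$ are such roots. Let $p\in\{2,3,7\}$ be different from $\ell$. Then $p$ divides the order of every $\lambda_i$, so the restriction of $\chi$ to $G_p$ is given by a vector of $\F_p^R$ whose support is exactly $I$. If $\chi$ were trivial on $G$, the set $I$ would be $p$-balanced for at least two primes $p$. This is excluded by Lemma \ref{l:group}(i).
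\end{proof}

The second property controls the singularities of the quotient. Recall that the {\bf age} of an automorphism of finite order, at a fixed point, is $\sum\theta_j$, where the eigenvalues of its differential are written $e^{2\pi i\theta_j}$ with $0\leq\theta_j<1$. We use the Reid--Tai criterion \cite{Reid,Tai} in the following form. Let a finite group act faithfully on a smooth projective variety, and assume that every element other than the identity has age at least $1$ at each of its fixed points. Then every invariant pluricanonical form descends to a regular pluricanonical form on any resolution of the quotient.

\begin{proposition}\label{p:kodaira}
A smooth projective model $Q$ of $M^r/G$ has Kodaira dimension zero.
\end{proposition}

\begin{proof}
The surface $M$ is an elliptic fibration over the $z$-line, in Weierstrass form. Its minimal model $S$ has seven fibers of type $II$ and one of type $II^*$. It is a K3 surface, with volume form $\omega=\diff x\wedge\diff z/y$ (see \cite{Kondo}). By uniqueness of the minimal model, $\sigma$ is an automorphism of $S$. By \eqref{eq:sigma}, $\sigma^*\omega=\zeta^{-13}\omega$.

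Let $a\in G$ be nonzero. Define integers $0\leq m_i<42$ by $m_i\equiv-13a_i$ modulo $42$. Since $13$ is prime to $42$, the vector $(m_i)$ is a nonzero element of $\Lambda$. At a fixed point of $\sigma^{a_i}$, the determinant of the differential is $\zeta^{m_i}$, because $\omega$ vanishes nowhere. The age of $\sigma^{a_i}$ at this point is nonnegative and congruent to $m_i/42$ modulo $1$, hence it is at least $m_i/42$. By Lemma \ref{l:group}(ii), the age of $a$ at any fixed point in $S^r$ is at least $\sum m_i/42\geq1$.

The $42$nd power of the volume form of $S^r$ is $G$-invariant, so it descends to a nonzero pluricanonical form on $Q$. Conversely, the pluricanonical forms of $Q$ pull back injectively to $S^r$. The Kodaira dimension of $Q$ is therefore zero.
\end{proof}

\section{A contractible variety fibered over $\C^r$}\label{s:contractible}

We now identify $R$ with $\{1,\ldots,r\}$. The lattice $\Lambda$ has a basis made of vectors with positive entries. To find one, complete a primitive vector with positive entries to a basis, and add a large multiple of it to the other basis vectors. Let $(b_{ij})$ be the matrix whose columns form such a basis, and put
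$$\tau_i(t)=\prod_{j=1}^rt_j^{b_{ij}}\qquad\text{for }t\in\C^r.$$
We define the affine variety
\begin{equation}\label{eq:Y}
Y:=\big\{(t,p_1,\ldots,p_r)\in\C^r\times(\C^4)^r\ \big|\ p_i\in V_{\tau_i(t)}\text{ for all }i\big\}\subset\C^{5r}.
\end{equation}
The projection $\pi:Y\to\C^r$ is a base change of $\VV^r\to\C^r$. It is smooth, has connected fibers, and has the section $p_1=\cdots=p_r=0$. So $Y$ is smooth and connected, of dimension $4r$.

Let $T=(\C^*)^r$ and $Y_T=\pi^{-1}(T)$. All the $\tau_i$ vanish outside $T$, so the fibers of $\pi$ over $\C^r\setminus T$ are isomorphic to $\C^{3r}$. To describe $Y_T$, let $\widetilde T\subset T\times T$ be the image of the homomorphism
$$T\to T\times T,\qquad \varrho\mapsto\big((\varrho_j^{42})_j,\ (\tau_i(\varrho))_i\big).$$
It is a torus of dimension $r$, and its points $(t,s)$ satisfy $s_i^{42}=\tau_i(t)$. The first projection $\widetilde T\to T$ is an isogeny. Since the columns of $(b_{ij})$ generate $\Lambda$, its kernel consists of the points $(1,(\zeta^{a_i})_i)$ with $a\in G$. The action \eqref{eq:action} gives a map
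\begin{equation}\label{eq:cover}
\widetilde T\times V^r\longrightarrow Y_T,\qquad(t,s,p_1,\ldots,p_r)\mapsto(t,\ s_1\cdot p_1,\ldots,s_r\cdot p_r),
\end{equation}
which identifies $\widetilde T\times V^r$ with the pull-back of $Y_T$ to $\widetilde T$. It is therefore an unramified Galois covering with group $G$. Here $a\in G$ acts on $V^r$ as in Section \ref{s:group}, and on $\widetilde T$ by $s_i\mapsto\zeta^{-a_i}s_i$. In particular, $Y_T\to T$ is a fiber bundle with fiber $V^r$, and its monodromy is a surjection $\pi_1(T)\to G$.

\begin{proposition}\label{p:birational}
The variety $Y$ is birational to $Q\times\bbP^{2r}$.
\end{proposition}

\begin{proof}
Let $K$ be the function field of $M^r$. By \eqref{eq:product}, the function field of $\widetilde T\times V^r$ is a purely transcendental extension $K(\xi_1,\ldots,\xi_{2r})$, where the $\xi_j$ are a basis of characters of $\widetilde T$ together with the coordinates $w_1,\ldots,w_r$. Each $\xi_j$ is an eigenvector of $G$. Since $G$ acts faithfully on $K$, the normal basis theorem provides a nonzero $f_j\in K$ which is an eigenvector with the same character. The field of invariants is then $K^G(\xi_1/f_1,\ldots,\xi_{2r}/f_{2r})$. By \eqref{eq:cover}, this is the function field of $Y$.
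\end{proof}

\begin{proposition}\label{p:contractible}
The variety $Y$ is contractible.
\end{proposition}

\begin{proof}
Since $V$ is simply connected, the zero section induces an isomorphism $\pi_1(T)\to\pi_1(Y_T)$. The group $\pi_1(Y_T)$ surjects onto $\pi_1(Y)$, and the zero section extends to $\C^r$. Hence $Y$ is simply connected.

Let $k$ be an algebraically closed field of positive characteristic. We compute the cohomology of $Y$ with compact supports by the Leray spectral sequence
$$H^p_c(\C^r,R^q\pi_!k)\ \Longrightarrow\ H_c^{p+q}(Y,k).$$
The stalk of $R^q\pi_!k$ at $t$ is $H^q_c(\pi^{-1}(t),k)$. Since $\pi$ is a holomorphic submersion with connected fibers of dimension $3r$, the sheaf $R^{6r}\pi_!k$ is the constant sheaf $k$, and the higher ones vanish.

Let $q<6r$. The stalks of $R^q\pi_!k$ vanish outside $T$, where the fibers are affine spaces. So this sheaf is the extension by zero of a local system on $T$, whose fiber is
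$$H^q_c(V^r,k)\simeq H_{6r-q}(V^r,k).$$
By Proposition \ref{p:characters}, this local system is an iterated extension of nontrivial local systems of rank one. A nontrivial local system of rank one on $\C^*$ has no cohomology with compact supports, and by the K\"unneth formula the same holds on $T$. Therefore all the terms with $q<6r$ vanish.

It follows that $H^*_c(Y,k)$ is one-dimensional and concentrated in degree $8r$. By Poincar\'e duality, the reduced homology of $Y$ with coefficients in $k$ is zero. This holds in every positive characteristic, and the integral homology of $Y$ is finitely generated, so $Y$ is acyclic over $\Z$. We conclude by the theorems of Hurewicz and Whitehead.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

A complex manifold $W$ is {\bf Oka} if, for every $m$, every holomorphic map to $W$ from a neighbourhood of a compact convex set $K\subset\C^m$ is a uniform limit on $K$ of holomorphic maps $\C^m\to W$. We need the following two results, which are Theorems 1.4 and 1.9 of \cite{ADGWX1}. We quote them in the form in which their authors restate them in \cite[Section 1]{ADGWX2}.

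\begin{theorem}[An, Du, Guo, Wang, Xie]\label{t:criterion}
\leavevmode
\begin{itemize}
\item[(i)] A strongly dominable complex manifold is Oka.
\item[(ii)] A complex manifold containing a dense Zariski open subset which is Oka is itself Oka.
\end{itemize}
\end{theorem}

\begin{proposition}\label{p:retract}
There is a holomorphic retraction $\C^{5r}\to Y$.
\end{proposition}

\begin{proof}
The open set $V^\circ$ is invariant under $\sigma$. The image $Y^\circ$ of $\widetilde T\times(V^\circ)^r$ by the covering \eqref{eq:cover} is a dense Zariski open subset of $Y$. It is strongly dominable, by Lemma \ref{l:dominable} and the exponential map of $\widetilde T$. By Theorem \ref{t:criterion}, $Y$ is Oka.

Since $Y$ is contractible, its identity map extends to a continuous map $\C^{5r}\to Y$. The Oka principle with interpolation \cite[Theorem 5.4.4]{Forstneric} says that a continuous map from a Stein manifold to an Oka manifold, which is holomorphic on a closed complex submanifold, agrees on that submanifold with a globally holomorphic map. This gives the retraction.
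\end{proof}

The last ingredient is the following statement.

\begin{theorem}\label{t:retract}
Let $Y\subset\C^m$ be a closed complex submanifold of dimension $d\geq1$, and assume that there is a holomorphic retraction $\C^m\to Y$. Then $Y\times\C^m$ is biholomorphic to $\C^{d+m}$.
\end{theorem}

This is a tool, independent of our example, and we do not claim it as a contribution of this paper. For lack of a reference we prove it in the Appendix.

\begin{proof}[Proof of Theorem \ref{t:main}]
The variety $Y$ of \eqref{eq:Y} has dimension $4r=448$, and it is a closed submanifold of $\C^{560}$. By Proposition \ref{p:retract} and Theorem \ref{t:retract}, $Y\times\C^{560}$ is biholomorphic to $\C^{1008}$. Thus, for $n\geq1008$, the smooth affine variety $Y\times\C^{n-448}$ is biholomorphic to $\C^n$. By Hironaka's theorem, it is the complement of a normal crossing divisor $D$ in a smooth projective variety $X$.

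By Proposition \ref{p:birational}, $X$ is birational to $Q\times\bbP^{n-224}$. The variety $Q$ has dimension $2r=224$, and Kodaira dimension zero by Proposition \ref{p:kodaira}. So $Q$ is not uniruled. Since $X$ dominates $Q$, it is not rationally connected.
\end{proof}

\section{Other birational types}\label{s:more}

Taking products, we see that the number of birational types of projective compactifications of $\C^n$ grows at least linearly with $n$.

\begin{corollary}
For every integer $k$ with $0\leq k\leq n/1008$, there is a smooth projective compactification of $\C^n$ birational to $Q^k\times\bbP^{n-224k}$. No two of them are stably birational.
\end{corollary}

\begin{proof}
Compactify $(Y\times\C^{560})^k\times\C^{n-1008k}$. As $Q^k$ is not uniruled, it is the base of the maximal rationally connected fibration of this variety. The dimension of this base is a stable birational invariant.
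\end{proof}

\begin{remark}
We do not know the smallest $n$ for which $\C^n$ has an irrational projective compactification; in particular, the case $n=3$ is not settled here. Our construction also says nothing about projective compactifications with second Betti number one, which are Fano and hence rationally connected.
\end{remark}

\section{Appendix: holomorphic retracts of $\C^m$}\label{s:appendix}

We prove Theorem \ref{t:retract}. The method is that of Forstneri\v{c} and Wold \cite{FW}, who embed thin tubes and then inflate them by automorphisms. We apply it alternately in $\C^{d+m}$ and in $Y\times\C^m$. We use the theorems of Oka--Weil, Grauert and Docquier--Grauert, for which we refer to \cite{Forstneric}, and the following theorem of Anders\'en and Lempert \cite[Theorem 2.1]{AL}: for $N\geq2$, a biholomorphism from an open ball of $\C^N$ onto a Runge domain of $\C^N$ is a locally uniform limit of automorphisms of $\C^N$. In this appendix, all maps and automorphisms are holomorphic.

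Let $\rho:\C^m\to Y$ be the retraction, and put
$$E=Y\times\C^{m-d},\qquad Z=E\times\C^d.$$
The manifold $Y$ is Stein and contractible, so the bundles $\ker\diff\rho_{|Y}$ and $TY$ are trivial. Choose holomorphic families of isomorphisms $A_x:\C^{m-d}\to\ker\diff\rho_x$ and $B_x:\C^d\to T_xY$, for $x\in Y$. We identify $Z$ with $Y\times\C^m$ by
$$(x,\nu,\kappa)\mapsto(x,\ x+A_x\nu+B_x\kappa).$$

The graph $\Gamma=\{(\rho(z),z)\mid z\in\C^m\}$ is a closed submanifold of $Z$, isomorphic to $\C^m$. Its normal bundle is trivial. By the Docquier--Grauert theorem, there is a biholomorphism $\gamma$ from a neighbourhood of $\C^m\times\{0\}$ in $\C^m\times\C^d$ onto a neighbourhood of $\Gamma$, with $\gamma(z,0)=(\rho(z),z)$.

The equation of $\Gamma$ is $\rho(x+A_x\nu+B_x\kappa)=x$, and its derivative with respect to $\kappa$ at $(x,0,0)$ is $B_x$. By the implicit function theorem, an open subset of $\Gamma$ is the graph $\kappa=h(x,\nu)$ of a map $h:U\to\C^d$, where $U$ is a neighbourhood of $Y\times\{0\}$ in $E$ and $h(x,0)=0$. Composing with $\Gamma\simeq\C^m$, we get an open embedding $\iota:U\to\C^m$ such that
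$$\iota(x,0)=x\qquad\text{and}\qquad\gamma(\iota(y),0)=(y,h(y))\in E\times\C^d\quad\text{for }y\in U.$$

Let $\Sigma(y,\kappa)=(y,\kappa-h(y))$. The map $(y,t)\mapsto\Sigma\circ\gamma(\iota(y),t)$ is a local biholomorphism near $U\times\{0\}$, and it fixes this set pointwise. Hence the derivative $J(y)$ of its second component with respect to $t$, at $(y,0)$, is an invertible matrix. We define an open embedding
$$\alpha:U\times\C^d\to\C^m\times\C^d,\qquad\alpha(y,t)=(\iota(y),\ J(y)^{-1}t).$$
If we write $\gamma\circ\alpha=(f,g)$, then, uniformly for $y$ in compact subsets of $U$,
\begin{equation}\label{eq:expansion}
f(y,t)=y+O(|t|),\qquad g(y,t)-h(f(y,t))=t+O(|t|^2).
\end{equation}

By an {\bf embedding} of a compact set $K$ we mean an injective map defined on a neighbourhood of $K$; source and target will always have dimension $d+m$. We call it {\bf Runge} if it sends every holomorphically convex compact subset of $K$ to a holomorphically convex set. Convexity is understood with respect to the ambient manifolds, $Z$ or $\C^{d+m}$. An embedding of $K\subset Z$ in $\C^{d+m}$ is {\bf tubular} if it has the form
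$$\Phi\circ\alpha\circ\Psi,\qquad\Phi\in\mathrm{Aut}(\C^{d+m}),\quad\Psi\in\mathrm{Aut}(Z),$$
where $\Psi(K)\subset C\times\C^d$ for some $\OO(E)$-convex compact set $C\subset U$. Every compact subset of $Z$ has a tubular embedding: take for $\Psi$ the scaling
$$\Psi_\delta(x,\nu,\kappa)=(x,\delta\nu,\delta\kappa)$$
with $\delta>0$ small.

\begin{lemma}\label{l:forth}
Let $\theta$ be a tubular embedding of a compact set $K\subset Z$, and let $L\subset\C^{d+m}$ be a closed ball containing $\theta(K)$. Then there are Runge embeddings $\beta$ of $L$ in $Z$ such that $\beta\circ\theta$ is arbitrarily close to the identity on $K$.
\end{lemma}

\begin{lemma}\label{l:back}
Let $\beta$ be a Runge embedding in $Z$ of a closed ball $L\subset\C^{d+m}$. Let $L'$ be a compact subset of the interior of $L$, and let $K\subset Z$ be a compact set containing $\beta(L)$. Then there are tubular embeddings $\theta$ of $K$ such that $\theta\circ\beta$ is arbitrarily close to the identity on $L'$.
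\end{lemma}

We first deduce the theorem from these two lemmas.

\begin{proof}[Proof of Theorem \ref{t:retract}]
Let $\bbB_j\subset\C^{d+m}$ be the closed ball of radius $j$ centered at the origin, with the convention $\bbB_0=\emptyset$. We construct by induction an exhaustion of $Z$ by compact sets
$$K_0\subset K_0'\subset K_0''\subset K_1\subset K_1'\subset K_1''\subset\cdots,$$
each contained in the interior of the next, and tubular embeddings $\theta_j$ of $K_j''$ such that $\theta_j(K_j)\supset\bbB_j$. For $j=0$, any choice will do.

Suppose that $\theta_j$ has been constructed. Choose $\delta_j>0$ such that every holomorphic map $Z\to\C^{d+m}$ which is within $\delta_j$ of $\theta_j$ on $K_j'$ is injective on $K_j$, and has $\bbB_j$ in its image. Put $\varepsilon_j=2^{-j-1}\min(1,\delta_0,\ldots,\delta_j)$. Take a closed ball $L'$ containing $\theta_j(K''_j)\cup\bbB_{j+2}$, and a closed ball $L$ containing $L'$ in its interior.

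Lemma \ref{l:forth} gives a Runge embedding $\beta$ of $L$. We take $\beta\circ\theta_j$ so close to the identity on $K_j''$ that every $p\in K_j'$ can be written
$$p=\beta\circ\theta_j(q),\qquad\text{with }q\in K_j''\text{ and }|\theta_j(q)-\theta_j(p)|<\varepsilon_j/2.$$
Choose the next three compact sets so that $K_{j+1}$ contains $\beta(L)$ and the $j$-th term of some fixed exhaustion of $Z$. Lemma \ref{l:back} gives a tubular embedding $\theta_{j+1}$ of $K_{j+1}''$ with $|\theta_{j+1}\circ\beta-\id|<\varepsilon_j/2$ on $L'$. By Brouwer's theorem, $\theta_{j+1}\circ\beta(\bbB_{j+2})$ contains $\bbB_{j+1}$, as required. Moreover, for $p$ and $q$ as above,
$$|\theta_{j+1}(p)-\theta_j(p)|\leq|\theta_{j+1}\circ\beta(\theta_j(q))-\theta_j(q)|+|\theta_j(q)-\theta_j(p)|<\varepsilon_j.$$

The sequence $(\theta_j)$ therefore converges, uniformly on compact sets, to a holomorphic map $Z\to\C^{d+m}$. For every $j$, this map is within $\delta_j$ of $\theta_j$ on $K_j'$. It is thus bijective, hence a biholomorphism.
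\end{proof}

The proofs of both lemmas rely on the following observation.

\begin{lemma}\label{l:convex}
Let $\phi:\Omega\to\Omega'$ be a biholomorphism between open subsets of Stein manifolds $W$ and $W'$. Let $C\subset\Omega$ be a compact set such that $\phi(C)$ is $\OO(W')$-convex. Then $C$ has a neighbourhood in $\Omega$ in which every $\OO(W)$-convex compact set has an $\OO(W')$-convex image.
\end{lemma}

\begin{proof}
The set $\phi(C)$ has a Stein open neighbourhood $N\subset\Omega'$ which is Runge in $W'$. An $\OO(W)$-convex compact subset of $\phi^{-1}(N)$ is $\OO(\phi^{-1}(N))$-convex. Its image is $\OO(N)$-convex, and therefore $\OO(W')$-convex.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:forth}]
We prove the statement for an arbitrary compact set $L\supset\theta(K)$. In this form it is invariant under automorphisms of $Z$ and of $\C^{d+m}$. So we may assume that $\theta=\alpha$ and that $K\subset C\times\C^d$, where $C\subset U$ is compact and $\OO(E)$-convex.

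Fix an $\OO(E)$-convex compact neighbourhood $C'\subset U$ of $C$. By the Oka--Weil theorem, for each $\varepsilon>0$ there is a map $h_\varepsilon:E\to\C^d$ with $|h_\varepsilon-h|\leq\varepsilon^2$ on $C'$. Define automorphisms of $\C^m\times\C^d$ and of $Z$ by
$$D_\varepsilon(z,t)=(z,\varepsilon t),\qquad\Sigma_\varepsilon(y,\kappa)=\Big(y,\ \frac{\kappa-h_\varepsilon(y)}{\varepsilon}\Big),$$
and put $\beta_\varepsilon=\Sigma_\varepsilon\circ\gamma\circ D_\varepsilon$.

Let $L_0\subset\C^m$ be a closed ball containing the projection of $L$. For small $\varepsilon$, the set $D_\varepsilon(L)$ lies in any prescribed neighbourhood of $L_0\times\{0\}$. The set $\gamma(L_0\times\{0\})$ is a ball in the closed submanifold $\Gamma\simeq\C^m$, so it is $\OO(Z)$-convex. By Lemma \ref{l:convex}, $\beta_\varepsilon$ is a Runge embedding of $L$ for small $\varepsilon$. Finally, $D_\varepsilon\circ\alpha(y,t)=\alpha(y,\varepsilon t)$, and \eqref{eq:expansion} gives, uniformly on $K$,
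$$\beta_\varepsilon\circ\alpha(y,t)=\Big(f(y,\varepsilon t),\ \frac{g(y,\varepsilon t)-h_\varepsilon(f(y,\varepsilon t))}{\varepsilon}\Big)=(y,t)+O(\varepsilon).$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:back}]
Let $C\subset Y$ be an $\OO(Y)$-convex compact set containing the projection of $K$. The image of $C\times\{0\}\times\{0\}$ under $\alpha$ is $C\times\{0\}\subset\C^m\times\C^d$. It is polynomially convex, because $Y$ is a closed submanifold of $\C^m$. By Lemma \ref{l:convex}, for small $\delta$ the tubular embedding $\alpha\circ\Psi_\delta$ of $K$ is Runge.

The composition $\phi=\alpha\circ\Psi_\delta\circ\beta$ is then a Runge embedding of $L$ in $\C^{d+m}$. The image of the interior of $L$ is exhausted by polynomially convex compact sets, so it is a Runge domain. By the Anders\'en--Lempert theorem, there are automorphisms $\phi_i$ of $\C^{d+m}$ converging to $\phi$ locally uniformly on the interior of $L$. Their inverses converge to $\phi^{-1}$ uniformly on $\phi(L')$. For large $i$, the tubular embedding $\theta=\phi_i^{-1}\circ\alpha\circ\Psi_\delta$ has the required property.
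\end{proof}

\end{document}
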